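\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ev}{ev}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
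\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\p}{\mathfrak{p}}

\begin{document}

\title[Weil-Stark elements and $p$-adic $L$-functions]{Weil-Stark elements and $p$-adic $L$-functions\\ of totally imaginary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $p$-adic $L$-functions and Stickelberger elements for totally imaginary number fields that need not contain a CM field. The construction uses supersingular abelian varieties and their non-algebraic formal lifts, and for each such field it applies to a set of primes of positive density. We prove a $p$-adic class number formula for these functions and, more generally, refined class number formulas whose leading terms are regulators of Weil-Stark elements.
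\end{abstract}

\thanks{MSC: 11R42, 11R27 (primary), 11S40, 11G15, 14L05 (secondary).}

\maketitle

\section{Introduction}

In \cite{bms1} Burns, Macias Castillo and Seo attach to each Galois extension of global fields a module of `Weil-Stark elements' in an exterior power of its unit group. For real abelian extensions of $\QQ$ they show that this module is generated by a cyclotomic number. The definition is cohomological, and the conjectures studied in \cite{bms2} predict that its output can always be computed analytically. This article concerns the $p$-adic side of that problem.

Here the first difficulty is to find an analytic object with which to compare Weil-Stark elements. Over totally real fields one has the $p$-adic $L$-functions of Deligne and Ribet \cite{dr} and the residue formula of Colmez \cite{colmez}. Over fields that contain a CM field one has the $p$-adic $L$-functions of Katz \cite{katz} and of Kings and Sprang \cite{ks1,ks2}. These functions interpolate critical values of Hecke $L$-series, and no other number fields have such values. We know of no earlier construction for a totally imaginary field without a CM subfield, although this is the typical case in every degree greater than two.

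We give such a construction. A totally imaginary field $K$ of degree $2r$ acts on a supersingular abelian variety of dimension $r$ in characteristic $p$ whenever its local degrees at $p$ are even. The variety lifts, with its action, to a formal abelian scheme in characteristic zero. If $K$ has no CM subfield then the lift is not algebraic, but its coherent cohomology still carries an Eisenstein class. Taking $r$-fold primitives of this class on the residue discs of torsion points produces a $p$-adic $L$-function for $K$ and a family of Stickelberger elements $\theta_{L,S}$ for abelian extensions $L/K$.

Our main result is Theorem \ref{main}. It states that the elements $\theta_{L,S}$ have bounded denominators, satisfy the Euler system relations, and have as leading terms the $p$-adic regulators of Weil-Stark elements. The resulting congruences are those that the conjecture of Mazur and Rubin \cite{mr} and Sano \cite{sano} predicts for regulators of Rubin-Stark elements. As a special case we obtain an analogue of Colmez's theorem,
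\[ \lim_{s\to 0}s\,\zeta_p(s)=\pm(\Nm\fc-1)\,\frac{h_KR_\lambda}{w_K}\prod_{\p\in P}\Bigl(1-\frac{1}{\Nm\p}\Bigr),\]
in which $\fc$ is a smoothing prime and $R_\lambda$ is a $p$-adic regulator of the units of $K$ (see Corollary \ref{residue}). If $K$ does contain a CM field, then these results hold for every $p$, including non-ordinary and ramified primes. We also prove an exactly integral version in which $p$-adic logarithms are replaced by reductions modulo primes.

We emphasise what is not proved. We expect $\theta_{L,S}$ to compute the regulator of a Rubin-Stark element at every character of $\Gal(L/K)$ (see Remark \ref{expectation}), but we establish the comparison with Weil-Stark elements only for leading terms at the trivial character. In particular, we obtain no new case of Stark's conjecture for complex $L$-series.

Several of our tools are borrowed. The use of equivariant coherent cohomology of abelian schemes is due to Kings and Sprang \cite{ks1}, following Beilinson, Kings and Levin \cite{bkl}, and we rigidify classes by trace maps as do Sharifi and Venkatesh \cite{sv}. The functionals of \S\ref{functionals} are an elementary form of the Fourier theory of \cite{st,ks2}. The cocycles of \S\ref{cocycles}, and their application to orders of vanishing, come from Dasgupta and Spie{\ss} \cite{ds}, and leading terms in the totally real case were studied by Hirose \cite{hirose}. Our use of partial Frobenius maps is suggested by the plectic formalism of Nekov\'a\v{r} and Scholl \cite{ns}.

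The article is arranged as follows. In \S\ref{formal} we construct the formal abelian schemes and define functionals on their formal groups. In \S\ref{stick} we define the Eisenstein classes, Stickelberger elements and $L$-functions, and we explain how elliptic units appear when $r=1$. In \S\ref{cnf} we state and prove the class number formulas.

\section{Formal abelian schemes}\label{formal}

Throughout, $K$ is a totally imaginary number field of degree $2r$ and $p$ is a prime. We write $k=\overline{\FF}_p$ for the residue field of $\CC_p$ and $\breve\QQ_p\subset\CC_p$ for the completion of the maximal unramified extension of $\QQ_p$.

\subsection{Admissible types}

Let $E\subset\CC_p$ be a finite extension of $\breve\QQ_p$ that contains all conjugates of $K$, and let $\co$ be its valuation ring. A `formal abelian scheme' over $\co$ is a compatible system of abelian schemes over the rings $\co/p^m$.

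\begin{definition}
A set $\Phi$ of $r$ embeddings $K\to\CC_p$ is `admissible' if, for some such $E$, there is a formal abelian scheme $\A$ over $\co$ of relative dimension $r$, with an action of $\co_K$, such that $K$ acts on ${\rm Lie}(\A)\otimes_\co E$ as $\bigoplus_{\sigma\in\Phi}\sigma$.
\end{definition}

\begin{proposition}\label{existence}
The set $\Phi$ is admissible in each of the following cases.
\begin{itemize}
\item[(i)] $\Phi$ is lifted from a CM type of a CM subfield of $K$.
\item[(ii)] For each $p$-adic place $\p$ of $K$ the degree $[K_\p:\QQ_p]$ is even and $\Phi$ contains exactly half of the embeddings that induce $\p$.
\end{itemize}
\end{proposition}

\begin{proof}
In case (i) there is an abelian variety of type $(\co_K,\Phi)$ over a number field. It has potentially good reduction, and we take the $p$-adic completion of a smooth model.

In case (ii) let $B$ be the quaternion algebra over $\QQ$ ramified at $p$ and $\infty$. All local degrees of $K$ at these places are even, and so $K$ splits $B$. Since $[K:\QQ]=2r$, it follows that $K$ embeds in ${\rm M}_r(B)$. This is the endomorphism algebra of the $r$-th power of a supersingular elliptic curve over $k$. After an isogeny we obtain a supersingular abelian variety $A$ over $k$ of dimension $r$ with an action of $\co_K$. Each group $A[\p^\infty]$ has height $[K_\p:\QQ_p]$ and slope $1/2$.

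Let $\Phi_\p$ be the set of embeddings in $\Phi$ that induce $\p$. For $E$ large enough there is a $p$-divisible group $H_\p$ over $\co$ of height $[K_\p:\QQ_p]$ with an action of $\co_{K_\p}$ of type $\Phi_\p$ (see \cite[\S3.7]{cco}). The isocrystals of $A[\p^\infty]$ and of the reduction of $H_\p$ are both free of rank one over $K_\p\otimes_{\QQ_p}\breve\QQ_p$ and have the same slope. They are therefore $K_\p$-linearly isomorphic. After dividing $A$ by a finite $\co_K$-stable subgroup scheme we can thus identify $A[p^\infty]$ with the reduction of $\prod_\p H_\p$. The Serre-Tate theorem \cite[Th. 1.2.1]{katzst} now lifts $A$ and its $\co_K$-action compatibly over all of the rings $\co/p^m$.
\end{proof}

\begin{remark}\label{density}
We call $p$ `quadratic for $K$' if it is unramified in $K$ and every $p$-adic place has residue degree two. Suppose that $M$ is a Galois extension of $\QQ$ containing $K$ and that a Frobenius element of $p$ in $\Gal(M/\QQ)$ is a complex conjugation. Then $p$ is quadratic for $K$ and the $p$-adic places of $K$ split completely in $M$. Hence Proposition \ref{existence}(ii) applies, for every $K$, to a set of primes of positive density. If $K$ has no CM subfield, then the theory of complex multiplication shows that $\A$ is not the completion of an abelian scheme.
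\end{remark}

\subsection{Functionals on the formal group}\label{functionals}

We now fix an admissible set $\Phi$ and a corresponding $\A$, with special fibre $A$. We write $P$ for the set of places induced by elements of $\Phi$ and set $\co_P:=\prod_{\p\in P}\co_{K_\p}$.

\subsubsection{} Let $\GG={\rm Spf}(\co[[t_1,\dots,t_r]])$ be the formal group of $\A$ and set
\[\Omega:=\co[[t_1,\dots,t_r]]\,dt_1\wedge\dots\wedge dt_r.\]
Since $\A[\p^\infty]$ has height $[K_\p:\QQ_p]$, it is either \'etale or connected, and it is connected exactly when $\p\in P$. Thus $\co_P$ acts on $\GG$, and $\T:=\Hom_{\co_{\CC_p}}(\GG,\widehat\GG_m)$ is a free $\co_P$-module of rank one. We fix a generator $x_0$ of $\T$ and set $\T^\times:=\co_P^\times x_0$. Each $x\in\T$ defines an invertible function $e_x$ on the open polydisc $\GG^{\rm an}$ over $\CC_p$.

Choose components $(z_\sigma)_{\sigma\in\Phi}$ of the logarithm of $\GG$ such that $[u]^*z_\sigma=\sigma(u)z_\sigma$ for $u\in\co_P$. Set $\omega:=\bigwedge_\sigma dz_\sigma$ and write $\partial_\sigma$ for the invariant derivation $\partial/\partial z_\sigma$. Then
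\[\partial_\sigma e_x=a_\sigma(x)e_x\quad\text{with}\quad a_\sigma(ux)=\sigma(u)a_\sigma(x).\]
By Tate \cite[\S4, Prop. 11]{tate} the forms $d\log e_x$ span the invariant differentials of $\GG$ over $\CC_p$. It follows that $|a_\sigma(x)|$ is non-zero and constant on $\T^\times$.

For sufficiently small $\delta\in|p|^\ZZ$ the logarithm identifies an $\co_P$-stable subgroup $B_0$ of $\GG^{\rm an}$ with the polydisc $|z_\sigma|\le\delta$. Set $B_i:=[p^i]^{-1}(B_0)$. The map $[p^i]:B_i\to B_0$ is a finite \'etale Galois covering whose group $\GG[p^i](\co_{\CC_p})$ is dual to $\T/p^i$. The ring of functions on $B_i$ therefore has the eigenspace decomposition
\begin{equation}\label{decomp}
\co(B_i)=\bigoplus_{x\in\T/p^i}e_x\mathcal{R}_i,
\end{equation}
where $\mathcal{R}_i$ is the Tate algebra of the polydisc $|z_\sigma|\le\delta|p|^{-i}$. On the summand indexed by $x$ one has $\partial_\sigma(e_xf)=e_x(a_\sigma(x)+\partial_\sigma)f$, and the operator $\partial_\sigma$ has norm $|p|^i/\delta$ on $\mathcal{R}_i$. As $i\to\infty$, the operator $\partial_\sigma/a_\sigma(x)$ on $e_x\mathcal{R}_i$ thus tends to the identity, uniformly for $x\in\T^\times$.

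\subsubsection{} A character $\chi:\co_P^\times\to\CC_p^\times$ is `$\Phi$-analytic' if there are $k_\sigma\in\CC_p$ such that $\chi(u)=\prod_{\sigma\in\Phi}\sigma(u)^{k_\sigma}$ for all $u$ close to $1$. Given such a character, take $i$ large and define an operator $D_\chi$ on (\ref{decomp}) as follows. It is zero on $e_x\mathcal{R}_i$ if $x\notin\T^\times$. If $x=ux_0$ with $u\in\co_P^\times$, then on $e_x\mathcal{R}_i$ it is
\[ D_\chi:=\chi(u)\prod_{\sigma\in\Phi}\bigl(\partial_\sigma/a_\sigma(x)\bigr)^{k_\sigma}\partial_\sigma^{-1},\]
with powers defined by the binomial series. Since $\chi$ is $\Phi$-analytic, this operator depends only on $x$ modulo $p^i$.

\begin{definition}
For $F\omega\in\Omega$ we set $\cL_\chi(F\omega):=(D_\chi F)(0)\in\CC_p$. When $\chi$ is trivial we write $\cL$ for $\cL_\chi$.
\end{definition}

In words, $\cL$ discards the components of $F$ outside $\T^\times$, takes the unique $r$-fold primitive that has components only in $\T^\times$, and evaluates it at the origin.

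\begin{lemma}\label{Lprops}
The map $\cL_\chi$ is independent of $i$ and has bounded image. It also has the following properties.
\begin{itemize}
\item[(i)] For $u\in\co_P^\times$ and $\eta\in\Omega$ one has $\cL_\chi([u]^*\eta)=\chi(u)\cL_\chi(\eta)$.
\item[(ii)] If $\chi_s=\exp(s\sum_\sigma k_\sigma\log_p\sigma)$, then $s\mapsto\cL_{\chi_s}(\eta)$ is analytic near $s=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Restriction maps $e_x\mathcal{R}_{i+1}$ continuously to $e_x\mathcal{R}_i$ and commutes with each $\partial_\sigma$, and this gives independence of $i$. The image is bounded because $D_\chi$ is continuous and the image of $\Omega$ in $\co(B_i)\omega$ is bounded.

The map $[u]^*$ sends $e_x\mathcal{R}_i$ to $e_{ux}\mathcal{R}_i$ and satisfies $\partial_\sigma[u]^*=\sigma(u)[u]^*\partial_\sigma$. Hence $D_\chi[u]^*=\chi(u)\prod_\sigma\sigma(u)^{-1}[u]^*D_\chi$. Claim (i) follows since $[u]^*\omega=\prod_\sigma\sigma(u)\cdot\omega$. For claim (ii), one value of $i$ serves for all small $s$, and $D_{\chi_s}$ is then a convergent power series in $s$.
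\end{proof}

\section{Stickelberger elements}\label{stick}

\subsection{The Eisenstein class}

We treat two cases together. The `logarithmic case' applies to every admissible $\Phi$. In the `tame case' we assume that $p$ is quadratic for $K$ and that $\Phi$ contains exactly one embedding above each $p$-adic place. We then set $N:=p^2-1$ and write $\mu$ for the subgroup $\FF_{p^2}^\times$ of $k^\times$. We use the following notation.
\[\begin{array}{c|ccc}
 & \Sigma & d & M\\ \hline
\text{logarithmic case} & \emptyset & r & \Omega\\
\text{tame case} & P & 2r & \mu^{\otimes r}
\end{array}\]

\subsubsection{} Fix a prime $\fc$ of $K$ that does not divide $p(p^2-1)w_K$, where $w_K$ is the number of roots of unity in $K$. Fix also a non-zero point $y\in A[\fc]$.

Let $\II$ be the group of finite ideles of $K$ with the components at $\fc$ and at the $p$-adic places outside $\Sigma$ omitted. Let $\Gamma$ be the group of $\gamma\in K^\times$ that are units at all of the omitted places and satisfy $\gamma\equiv1\pmod\fc$. We regard $\Gamma$ as a subgroup of $\II$. It acts on $\Omega$ by $\gamma\cdot\eta:=[\gamma^{-1}]^*\eta$, and it acts trivially on $\mu^{\otimes r}$.

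Let $V$ be the ring of finite adeles of $K$ away from $p\fc$, and let $\cS$ be the group of locally constant compactly supported functions $V\to\ZZ$. Evaluation at $0$ gives an exact sequence of $\Gamma$-modules
\begin{equation}\label{Sseq}
0\to\cS^\circ\to\cS\to\ZZ\to0.
\end{equation}
For any $\Gamma$-module $M'$ we write
$\partial:H^{d-1}(\Gamma,\Hom(\cS^\circ,M'))\to H^d(\Gamma,M')$
for the associated connecting map.

We let $\fa$ run over the fractional ideals defined by elements of $\II$, and we write $\hat\fa$ for the closure of $\fa$ in $V$. We use the Serre tensor products $\A_\fa:=\fa\otimes_{\co_K}\A$ in the logarithmic case and $A_\fa:=\fa\otimes_{\co_K}A$ in both cases. We fix an $\co_K$-linear identification of $V/\hat\co_K$ with the group of points of $A$ that are killed by an ideal prime to $p\fc$. This identifies $V/\hat\fa$ with the corresponding subgroup of $A_\fa(k)$. Since $\fa$ is prime to $\fc$, we can also regard $y$ as a point of $A_\fa$.

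For $m\ge1$ we define an \'etale sheaf $\mathcal{F}_{\fa,m}$ on $A_\fa$. In the logarithmic case it is the sheaf of relative $r$-forms on $\A_\fa$ modulo $p^m$. In the tame case it is the constant sheaf $\mu^{\otimes r}$. For $\fa\subseteq\fb$ the natural isogeny $f:A_\fa\to A_\fb$ is \'etale in the logarithmic case. In the tame case it is the composite of an \'etale isogeny and a purely inseparable isogeny whose degree is a power of $p^2$. In both cases summation over fibres gives a surjective trace map $f_*\mathcal{F}_{\fa,m}\to\mathcal{F}_{\fb,m}$.

\subsubsection{} Let $C_{\fa,m}$ be the complex of global sections of the Godement resolution of $\mathcal{F}_{\fa,m}$, formed with the points of $A_\fa(k)$. Its term in degree zero is the product of all stalks of $\mathcal{F}_{\fa,m}$. This resolution is exact as a functor and commutes with finite direct images. Trace maps and reduction in $m$ therefore make the complexes $C_{\fa,m}$ into a countable inverse system with surjective transition maps. We set
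\[C:=\varprojlim_{\fa,m}C_{\fa,m}.\]
Each $\gamma\in\Gamma$ acts on $C$ by means of the isomorphisms $A_\fa\cong A_{\gamma\fa}$ that it induces.

For $x\in\{0,y\}$ the sections supported at $x$ form a $\Gamma$-stable subcomplex $Z_x$ of $C$. By excision, the transition maps of this subsystem are bijective in the variable $\fa$, and they are surjective in the variable $m$. Hence $H^j(Z_x)=0$ for $j\ne d$, and $H^d(Z_x)$ contains the fundamental class $[x]$ of the torsion section through $x$. This class is fixed by $\Gamma$. (In the tame case we use here that all inseparable degrees are congruent to $1$ modulo $N$.) Setting $Z:=Z_0\oplus Z_y$, we can thus regard $[0]$ and $[y]$ as elements of $H^d(\Gamma,Z)=H^d(Z)^\Gamma$.

In the logarithmic case we fix an integer $a>1$ in $\Gamma$ and set $D:=\prod_{i=1}^r(a^i-1)$. In the tame case we set $D:=1$.

\begin{lemma}\label{lift}
There is an element $\xi$ of $H^{d-1}(\Gamma,C/Z)$ whose image in $H^d(\Gamma,Z)$ is $D([0]-[y])$. The element $D\xi$ is independent of the choice of $\xi$.
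\end{lemma}

\begin{proof}
The classes $[0]$ and $[y]$ have the same image in the top cohomology of each $\mathcal{F}_{\fa,m}$, since both have trace $1$. We shall see that $H^j(C)=\varprojlim H^j(C_{\fa,m})$ for all $j$. It then suffices to show that $D$ annihilates both $H^{d-1}(\Gamma,C)$ and the kernel of $H^d(\Gamma,C)\to H^d(C)$.

In the tame case the trace along multiplication by $N$ acts on $H^j(A_\fa,\mu^{\otimes r})$ as $N^{2r-j}$. The inverse system of these finite groups is therefore pro-zero for $j<d$. Thus $H^j(C)=0$ for $j<d$ and the assertion follows.

In the logarithmic case $H^j(C_{\fa,m})$ is the free $\co/p^m$-module $H^0(\Omega^r)\otimes\bigwedge^jH^1(\co)$ of the reduction of $\A_\fa$, and its formation commutes with reduction in $m$. For an integer $b$ prime to $p$ one has $[b]^*=b^{r+j}$ on this module. Since $[b]_*[b]^*=b^{2r}$, it follows that $[b]_*=b^{r-j}$. Every isogeny $\A_\fa\to\A_\fb$ divides some such $[b]$, and so the transition maps in $\fa$ are bijective on cohomology. Hence $H^j(C)=\varprojlim H^j(C_{\fa,m})$, and $a\in\Gamma$ acts on this group as $a^{r-j}$. On the other hand $a$ acts trivially on $H^i(\Gamma,H^j(C))$, because $\Gamma$ is abelian. The latter group is thus annihilated by $a^{r-j}-1$, and the assertion follows from the hypercohomology spectral sequence.
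\end{proof}

\subsubsection{} For $x\in V/\hat\fa$ the stalk of $\mathcal{F}_{\fa,m}$ at $x$ is equal to $M$ in the tame case. In the logarithmic case it maps to $\Omega/p^m$. To see this, lift $x$ to a torsion section, translate it to the origin, and identify the formal group of $\A_\fa$ with $\GG$, which is possible since $\fa$ is prime to $p$.

An element of $C^0$ therefore assigns an element of $M$ to each coset $x+\hat\fa$ in $V$. Compatibility with traces says precisely that this assignment is finitely additive. We obtain a $\Gamma$-equivariant map of complexes
\[\ev:C\to\Hom(\cS,M)[0].\]
It annihilates $Z_y$ and sends $Z_0$ to the submodule $M$ of distributions supported at $0$. It thus induces a map $C/Z\to\Hom(\cS^\circ,M)[0]$.

\begin{definition}
The `Eisenstein class' and the `Gysin class' are
\[\kappa:=D^{-2}\ev(D\xi)\in H^{d-1}(\Gamma,\Hom(\cS^\circ,D^{-2}M))\quad\text{and}\quad e:=\ev([0])\in H^d(\Gamma,M).\]
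\end{definition}

By construction one has
\begin{equation}\label{boundary}
\partial\kappa=e\quad\text{in }H^d(\Gamma,D^{-2}M).
\end{equation}

When $\A$ is algebraic, $\xi$ is a variant with trivial coefficients of the equivariant class of \cite{ks1}, from whose derivatives at torsion points Kings and Sprang obtain critical Hecke $L$-values. We do not use this comparison.

\subsection{The general construction}

\subsubsection{} In the logarithmic case we use Lemma \ref{Lprops} to fix an integer $c$ such that $\cL(D^{-2}\Omega)$ is contained in $R:=p^{-c}\co_{\CC_p}$. In the tame case we set $R:=\mu^{\otimes r}$ and let $\cL$ denote the identity map. In both cases $\cL$ is $\Gamma$-invariant, and so $\cL\kappa$ belongs to $H^{d-1}(\Gamma,\Hom(\cS^\circ,R))$.

Let $S$ be a finite set of finite places of $K$ prime to $p\fc$. We write $\UU_S$ for the group of ideles in $\II$ that are units outside $S\cup\Sigma$, and we set
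\[U_S:=\Gamma\cap\UU_S\quad\text{and}\quad\Cl_S:=\II/\Gamma\UU_S.\]
These are the group of $(S\cup\Sigma)$-units congruent to $1$ modulo $\fc$ and the corresponding ray class group. The group $U_S$ is free abelian of rank $d-1+|S|$, and we fix a generator $[U_S]$ of its top integral homology group.

We say that a pair $(L,S)$ is `allowed' if $S$ is non-empty, $L/K$ is a finite abelian extension unramified outside $S$, and every place in $\Sigma$ splits completely in $L$. Fix such a pair and set $G:=\Gal(L/K)$ and $R[G]:=R\otimes_\ZZ\ZZ[G]$. We normalise the reciprocity map $\rec:\II\to G$ so that a uniformiser $\varpi_v$ at an unramified place $v$ is sent to the arithmetic Frobenius $\Fr_v$. This map is trivial on $\Gamma$. The formula
\begin{equation}\label{twist}
(b\cdot\varphi)(x):=\rec(b)\varphi(b^{-1}x)
\end{equation}
therefore extends the action of $\Gamma$ on $\cS\otimes\ZZ[G]$ to an action of $\II$. We use the same formula for the action of $K_v^\times$ on functions on $K_v$.

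For $v\in S$ let $\nu_v:K_v\to\ZZ[G]$ be the function that is equal to $\rec$ on $\co_v^\times$ and is zero elsewhere. Set
\[\nu_S:=\bigotimes_{v\in S}\nu_v\otimes\bigotimes_{v\notin S,\ v\nmid p\fc}1_{\co_v}\in\cS^\circ\otimes\ZZ[G].\]
This function is fixed by $\UU_\emptyset$.

\begin{definition}\label{theta}
The `Stickelberger element' of $(L,S)$ is
\[\theta_{L,S}:=\sum_{b\in\Cl_\emptyset}\bigl\langle\cL\kappa\cup(b\cdot\nu_S),[U_\emptyset]\bigr\rangle\in R[G].\]
\end{definition}

Here $\cL\kappa$ is restricted to $U_\emptyset$ and $b\cdot\nu_S$ is regarded as a class of degree zero. Each summand depends only on the class of $b$, since $\kappa$ is defined on the abelian group $\Gamma$ and $\Gamma$ acts trivially on $R[G]$. The module $R$ is independent of $(L,S)$, and so the elements $\theta_{L,S}$ have uniformly bounded denominators.

\subsubsection{} In the logarithmic case the same formula defines a $p$-adic $L$-function. Let $S$ be non-empty and let $\psi$ be a continuous $\CC_p^\times$-valued idele class character of $K$ that is unramified outside $S\cup P$. Assume that its restriction $\psi_P$ to $\co_P^\times$ is $\Phi$-analytic, and set $\chi:=\psi_P^{-1}$.

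Replacing $\rec$ by $\psi$ in (\ref{twist}) and in the definition of $\nu_S$ gives an $\II$-module $\cS^\circ_\psi$ and an element $\nu_{S,\psi}$ of it. On the subgroup $\Gamma$ of $\II$ the character $\psi$ agrees with $\chi$. Lemma \ref{Lprops}(i) therefore shows that $\cL_\chi\kappa$ is a class in $H^{r-1}(\Gamma,\Hom_{\CC_p}(\cS^\circ_\psi,\CC_p))$.

\begin{definition}\label{Lp}
We set
\[L_{p,S}(\psi):=\sum_{b\in\Cl_\emptyset}\bigl\langle\cL_\chi\kappa\cup(b\cdot\nu_{S,\psi}),[U_\emptyset]\bigr\rangle\in\CC_p.\]
\end{definition}

If $\psi$ is a character of $G$ for an allowed pair $(L,S)$, then $L_{p,S}(\psi)=\psi(\theta_{L,S})$.

\subsection{Elliptic units}

Suppose that $r=1$ and that we are in the logarithmic case, so that $P=\{\p\}$ and $\A$ is the completion of an elliptic curve. Let $n$ be the order of $y$ and let $f_\fa$ be a function on $\A_\fa$ with divisor $n([0]-[y])$. The forms $n^{-1}d\log f_\fa$ are compatible with traces and with the action of $\Gamma$, and so they represent $D^{-1}\xi$.

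The projection of (\ref{decomp}) onto the summands indexed by $\T^\times$ subtracts from a function its average over the translations by $\GG[\p]$. For a unit $F$ of $\co[[t_1]]$ one therefore has
\[\cL(d\log F)=\log_pF(0)-\frac{1}{\Nm\p}\sum_{t\in\GG[\p]}\log_pF(t).\]
Up to normalisation, the values of $f_\fa$ at torsion points are elliptic units. Thus Definition \ref{theta} gives the combination of their $p$-adic logarithms that occurs in the $p$-adic Kronecker limit formula (cf. \cite[Chap. II, \S5]{deshalit}).

\section{Class number formulas}\label{cnf}

\subsection{Statement of the main result}

Let $(L,S)$ be an allowed pair and write $S=\{v_0,v_1,\dots,v_n\}$. Let $u_1,\dots,u_{r+n}$ be a basis of the group of $S$-units of $K$ that are congruent to $1$ modulo $\fc$. Let $h_S$ be the order of the ray class group of $\co_{K,S}$ modulo $\fc$, and set
\[\varepsilon_S:=h_S\cdot u_1\wedge\dots\wedge u_{r+n}.\]
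By \cite[Th. 5.2(i) and (ii)]{bms1}, applied to the trivial extension of $K$ with $T=\{\fc\}$, this element generates the $T$-modified module of Weil-Stark elements of rank $r+n$. By the analytic class number formula it is also, up to sign, the corresponding Rubin-Stark element.

We define an alternating form of degree $r$ on the $S$-units of $K$ by
\[{\rm Reg}:=\begin{cases}\E\cdot\bigwedge_{\sigma\in\Phi}(\log_p\circ\,\sigma)&\text{in the logarithmic case,}\\[2pt] \bigwedge_{\p\in P}\tau_\p&\text{in the tame case.}\end{cases}\]
Here $\E:=\prod_{\p\in P}(1-\Nm\p^{-1})$. For $u\in K_\p^\times$, the element $\tau_\p(u)\in\mu$ is the image in $k$ of $\sigma(up^{-\ord_\p(u)})$, where $\sigma\in\Phi$ is the embedding that induces $\p$.

Let $I$ be the augmentation ideal of $\ZZ[G]$, and let $I_i$ be the ideal generated by the elements $g-1$ with $g$ in the decomposition group of $v_i$. We set $J:=I_1\cdots I_n$, so that $J=\ZZ[G]$ if $n=0$. Finally we write $\rho_i:K^\times\to I_i/II_i$ for the homomorphism $u\mapsto\rec_{v_i}(u)-1$ given by the local reciprocity map at $v_i$.

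\begin{theorem}\label{main}
Let $K$ be a totally imaginary field and $\Phi$ an admissible set of embeddings. In both the logarithmic and the tame case, the following hold for every allowed pair $(L,S)$.
\begin{itemize}
\item[(i)] If $K\subseteq L'\subseteq L$, then the image of $\theta_{L,S}$ in $R[\Gal(L'/K)]$ is $\theta_{L',S}$. If $v\notin S$ is a finite place prime to $p\fc$, then $\theta_{L,S\cup\{v\}}=(1-\Fr_v^{-1})\theta_{L,S}$.
\item[(ii)] The element $\theta_{L,S}$ belongs to $J\cdot R[G]$.
\item[(iii)] The form ${\rm Reg}$ takes values in $R$ on the group generated by the elements $u_j$, and
\[\theta_{L,S}\equiv\pm({\rm Reg}\wedge\rho_1\wedge\dots\wedge\rho_n)(\varepsilon_S)\pmod{IJ\cdot R[G]},\]
with a sign that is independent of $L$.
\end{itemize}
\end{theorem}

By Remark \ref{density}, for any abelian extension $L$ of any totally imaginary field $K$, and any integer $m$, there is a set of primes $p$ of positive density for which both cases apply and $m$ divides $N$.

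For the first consequence we work in the logarithmic case. Since $\co_K^\times$ has rank $r-1$, there is a non-zero vector $(k_\sigma)\in\CC_p^\Phi$ such that $\sum_\sigma k_\sigma\log_p\sigma$ vanishes on $\co_K^\times$. This homomorphism on $(\co_K\otimes\ZZ_p)^\times$ extends uniquely to a continuous homomorphism $\lambda$ from the idele class group of $K$ to $\CC_p$. For a system of fundamental units $\epsilon_1,\dots,\epsilon_{r-1}$ we define $R_\lambda\in\CC_p$ by the identity
\[\det\bigl(\log_p\sigma(\epsilon_1),\dots,\log_p\sigma(\epsilon_{r-1}),X_\sigma\bigr)_{\sigma\in\Phi}=R_\lambda\cdot\sum_{\sigma\in\Phi}k_\sigma X_\sigma\]
of linear forms. This makes sense because the left hand side is either zero or spans the space of linear forms that vanish on the first $r-1$ columns.

\begin{corollary}\label{residue}
Let $v$ be a place prime to $p\fc$ with $\lambda(\varpi_v)\ne0$. The function
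\[\zeta_p(s):=\frac{L_{p,\{v\}}(\exp(s\lambda))}{1-\exp(-s\lambda(\varpi_v))}\]
is meromorphic near $s=0$ and is independent of $v$. It satisfies
\[\lim_{s\to0}s\,\zeta_p(s)=\pm(\Nm\fc-1)\,\frac{h_KR_\lambda}{w_K}\prod_{\p\in P}\Bigl(1-\frac1{\Nm\p}\Bigr).\]
\end{corollary}

\begin{example}
If $r=2$, then $R_\lambda\ne0$ and so $\zeta_p(s)$ has a simple pole. This applies, for instance, to $p=2$ and the field generated by a root of $X^4+X+1$. That field is totally imaginary, has no subfield other than $\QQ$, and has only one $2$-adic place.

More generally, if $K$ has only one $p$-adic place, then every set $\Phi$ of $r$ embeddings is admissible. In this case Leopoldt's conjecture holds for $K$ at $p$ if and only if $\zeta_p(s)$ has a pole for some choice of $\Phi$.
\end{example}

\begin{remark}\label{expectation}
Extend each $\sigma\in\Phi$ to $L$, and for an $S$-unit $u$ of $L$ set $\ell_\sigma(u):=\sum_{g\in G}\log_p(\sigma(gu))g^{-1}$. Suppose that the Rubin-Stark conjecture holds, and let $\eta_{L,S}$ be the $\{\fc\}$-modified Rubin-Stark element relative to the archimedean places. In the logarithmic case we expect that, for some $g\in G$,
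\[\theta_{L,S}=\pm g\prod_{\p\in P}\Bigl(1-\frac{\Fr_\p}{\Nm\p}\Bigr)\cdot\Bigl(\bigwedge_{\sigma\in\Phi}\ell_\sigma\Bigr)(\eta_{L,S}).\]
We do not prove this. The conjecture of Mazur, Rubin and Sano predicts that the right hand side satisfies the congruence of Theorem \ref{main}(iii), and that conjecture follows from the equivariant Tamagawa number conjecture by \cite[\S5]{bks}. Theorem \ref{main} proves the congruence unconditionally for the left hand side.
\end{remark}

\subsection{Reduction steps}

We first compute the Gysin class $e$. We then express $\theta_{L,S}$ in terms of $S$-units.

\subsubsection{} Let a group $\Delta$ act on a noetherian ring, preserving an ideal $\mathfrak{t}=(t_1,\dots,t_r)$, and act semilinearly on a module $W$ on which $t_1,\dots,t_r$ is a regular sequence. The local cohomology of $W$ along $\mathfrak{t}$ is concentrated in degree $r$, and we write its elements in the usual way as generalised fractions. Forgetting supports gives a map
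\[\mathrm{g}:H^r_{\mathfrak{t}}(W)^\Delta=H^r(\Delta,R\Gamma_{\mathfrak{t}}(W))\to H^r(\Delta,W).\]
This map is functorial, is compatible with enlarging the support, and sends exterior products to cup products up to a sign depending only on the degrees. For $r=1$ it is, up to sign, the connecting map of the sequence $0\to W\to W[1/t_1]\to H^1_{\mathfrak{t}}(W)\to0$.

\begin{proposition}\label{logGysin}
In the logarithmic case, for all $\gamma_1,\dots,\gamma_r\in\Gamma$ one has
\[\langle\cL e,\gamma_1\wedge\dots\wedge\gamma_r\rangle=\pm\E\cdot\det(\log_p\sigma(\gamma_j))_{\sigma,j},\]
with a sign that is independent of the elements $\gamma_j$.
\end{proposition}

\begin{proof}
Let $\Delta:=\ZZ^r$ act through the elements $\gamma_j$. The projection of the stalk of a Godement resolution onto the stalk of the sheaf is a left inverse to the augmentation. The restriction of $\ev$ to $Z_0$ therefore represents the map that forgets supports and then completes at the origin. It follows that $e$ agrees, modulo every power of $p$, with the image under $\mathrm{g}$ of the fundamental class
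\[\alpha:=[dt_1\wedge\dots\wedge dt_r/t_1\cdots t_r]\in H^r_{\mathfrak{t}}(\Omega).\]
Since $\cL$ is bounded, it is enough to compute $\cL\,\mathrm{g}(\alpha)$.

Fix $i$ large enough that $\cL$ is defined on $\co(B_i)\omega$. Replacing each $\gamma_j$ by $\gamma_j^m$ multiplies both sides of the formula by $m^r$. We may thus assume that the $\gamma_j$ are as close to $1$ in $\co_P^\times$ as we wish. In particular we assume that $\Delta$ preserves each summand of (\ref{decomp}).

The functions $z_\sigma$ generate the ideal of the reduced subspace $\GG[p^i]$ of $B_i$. Let $x$ run over a set of representatives of $\T/p^i$. The function $|\T/p^i|^{-1}\sum_xe_x$ takes the value $1$ at the origin and vanishes at the other points of $\GG[p^i]$. Since the fundamental class of a point does not depend on the choice of coordinates, the image of $\alpha$ in the local cohomology of $\co(B_i)\omega$ along $\GG[p^i]$ is
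\[\frac{1}{|\T/p^i|}\sum_x\alpha_x\quad\text{with}\quad\alpha_x:=\Bigl[e_x\omega\Big/\prod_\sigma z_\sigma\Bigr].\]
Each $\alpha_x$ is a $\Delta$-invariant local cohomology class of the summand $e_x\mathcal{R}_i\omega$. The functional $\cL$ vanishes on this summand unless $x\in\T^\times$, and the proportion of such $x$ is $\E$. It therefore suffices to show that for $x\in\T^\times$ the class $\cL\,\mathrm{g}(\alpha_x)$ is, up to a sign independent of $x$, the cup product of the homomorphisms $\log_p\circ\,\sigma$.

For $u$ sufficiently close to $1$ one has
\[e_{ux}=e_x\prod_\sigma\exp\bigl(a_\sigma(x)(\sigma(u)-1)z_\sigma\bigr)\]
on $B_i$. Indeed, both $e_{ux}/e_x$ and the product belong to $\mathcal{R}_i$, and they have the same Taylor series at the origin. Thus the action of $\Delta$, the class $\alpha_x$ and the functional $\cL$ all factor as products over $\sigma\in\Phi$, and we are reduced to a computation in one variable.

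Write $z=z_\sigma$ and $a=a_\sigma(x)$, and regard $e^{az}$ as a formal symbol. The one-variable module consists of the forms $e^{az}f(z)dz$ with $f$ in the Tate algebra of radius $\delta|p|^{-i}$. An element $\gamma$ acts by the substitution $z\mapsto wz$ with $w=\sigma(\gamma)^{-1}$, and the functional sends $e^{az}f\,dz$ to $((a+\partial_\sigma)^{-1}f)(0)$. The image of $[e^{az}dz/z]$ under the connecting map is the cocycle
\[\gamma\mapsto e^{az}\,\frac{\exp(a(w-1)z)-1}{z}\,dz=e^{az}\sum_{j\ge1}\frac{a^j(w-1)^j}{j!}z^{j-1}dz.\]
Now $((a+\partial_\sigma)^{-1}z^{j-1})(0)=(-1)^{j-1}(j-1)!\,a^{-j}$. The functional therefore sends this cocycle to
\[\gamma\mapsto\sum_{j\ge1}(-1)^{j-1}\frac{(w-1)^j}{j}=-\log_p\sigma(\gamma),\]
as required.
\end{proof}

\begin{proposition}\label{tameGysin}
In the tame case, the restriction of $e$ to any finitely generated subgroup $\Delta$ of $\Gamma$ is the alternating form $\pm\bigwedge_{\p\in P}(\ord_\p\wedge\tau_\p)$.
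\end{proposition}

\begin{proof}
The formal group of $A$ is a product over $\p\in P$ of one-dimensional formal groups ${\rm Spf}(k[[t_\p]])$ of height two. The action of $\co_{K_\p}$ on the factor at $\p$ extends to an action of $K_\p^\times$ on the perfection of $k[[t_\p]]$, and perfection does not change \'etale cohomology.

The class $e$ is obtained from the equivariant class of the closed point by forgetting supports. It can be computed after pulling back to the perfection of the completed local ring of $A$ at $0$. There the class of the closed point is the cup product of the classes of the divisors $t_\p=0$. Hence $e$ is, up to sign, a cup product of classes $e_\p\in H^2(K_\p^\times,\mu)$, each defined in one variable.

Write $t=t_\p$ and $q=p^2$. The class of the divisor $t=0$ is the boundary of the class of the $\mu$-torsor $Y^N=t$ over the punctured spectrum. Up to sign, $e_\p$ is therefore the class of the central extension of $K_\p^\times$ by $\mu$ that is formed by all lifts of the action to this torsor. On a free abelian group of finite rank such a class is determined by its commutator pairing.

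A unit $u$ acts by $t\mapsto\tau_\p(u)t+\cdots$, and so it lifts to $Y\mapsto\beta Y+\cdots$ with $\beta^N=\tau_\p(u)$. The element $p$ acts by a series of order $q$, and so it lifts to $Y\mapsto\beta'Y^q+\cdots$ with $\beta'\ne0$. The two composites of these lifts have leading coefficients $\beta'\beta^q$ and $\beta\beta'$. Their commutator is thus $\beta^{\pm(q-1)}=\tau_\p(u)^{\pm1}$. The same comparison shows that the lifts of two units commute. The commutator pairing is therefore $\pm\ord_\p\wedge\tau_\p$.
\end{proof}

\subsubsection{}\label{cocycles} Fix an allowed pair $(L,S)$ with $S=\{v_0,\dots,v_n\}$. For $v\in S$ and $u\in K_v^\times$ we define locally constant compactly supported functions $K_v\to\ZZ[G]$ by
\[c_v(u):=\rec\cdot(1_{u\co_v}-1_{\co_v})\quad\text{and}\quad c_v'(u):=c_v(u)-(u\cdot1_{\co_v}-1_{\co_v}).\]
Here $\rec$ is regarded as a function on $K_v^\times$, and $u\cdot1_{\co_v}=\rec(u)1_{u\co_v}$ by (\ref{twist}). The map $c_v$ is a cocycle, since on $K_v^\times$ it is the coboundary of $\rec\cdot1_{\co_v}$, and its values vanish near $0$. The cocycle $c'_v$ is cohomologous to $c_v$. The functions $c'_{v_i}(u)$ take values in $I_i$, and
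\begin{equation}\label{atzero}
c'_{v_i}(u)(0)=1-\rec_{v_i}(u).
\end{equation}

For $0\le j\le n+1$ set $S_j:=\{v_0,\dots,v_{j-1}\}$. Let $\nu^{(j)}$ be the tensor product of the factors of $\nu_S$ at the places outside $S_j$. It is fixed by $U_{S_j}$, and so we obtain a class
\[\beta_j:=(c_{v_0}\cup\dots\cup c_{v_{j-1}})\otimes\nu^{(j)}\in H^j(U_{S_j},\cS^\circ\otimes\ZZ[G]).\]

\begin{lemma}\label{Sunits}
For each $j$, and any set of representatives $b$ of $\Cl_{S_j}$, one has
\[\theta_{L,S}=\pm\sum_b\bigl\langle\cL\kappa\cup(b\cdot\beta_j),[U_{S_j}]\bigr\rangle,\]
with a sign that is independent of $L$.
\end{lemma}

\begin{proof}
For $j=0$ this is Definition \ref{theta}. To pass from $j$ to $j+1$, set $v:=v_j$ and write $U_{S_{j+1}}=U_{S_j}\times\gamma^\ZZ$ with $f:=\ord_v(\gamma)>0$. The cocycle $c_v$ vanishes on $U_{S_j}$ and its values are fixed by this group. It is thus inflated from $\gamma^\ZZ$, and
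\[c_v(\gamma)=-\sum_{i=0}^{f-1}\varpi_v^i\cdot\nu_v.\]
By the K\"unneth formula, the cap product of $c_v$ with $[U_{S_{j+1}}]$ is, up to sign, the corestriction of $c_v(\gamma)\otimes[U_{S_j}]$. The projection formula then gives
\[\bigl\langle\cL\kappa\cup(b\cdot\beta_{j+1}),[U_{S_{j+1}}]\bigr\rangle=\pm\sum_{i=0}^{f-1}\bigl\langle\cL\kappa\cup(b\varpi_v^i\cdot\beta_j),[U_{S_j}]\bigr\rangle.\]
The order of $\varpi_v$ in $\Cl_{S_j}$ is $f$. As $b$ runs over representatives of $\Cl_{S_{j+1}}$, the elements $b\varpi_v^i$ therefore run over representatives of $\Cl_{S_j}$. The result follows by induction.
\end{proof}

\subsection{The proof of Theorem \ref{main}}

\subsubsection{} The first assertion of claim (i) is clear from Definition \ref{theta}. If $v\notin S$, then $L/K$ is unramified at $v$, and so
\[\nu_v=1_{\co_v}-1_{\varpi_v\co_v}=1_{\co_v}-\Fr_v^{-1}(\varpi_v\cdot1_{\co_v}).\]
Hence $\nu_{S\cup\{v\}}=\nu_S-\Fr_v^{-1}(\varpi_v\cdot\nu_S)$. The second assertion follows because multiplication by $\varpi_v$ permutes $\Cl_\emptyset$. The same argument applied to Definition \ref{Lp} shows that
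\begin{equation}\label{Euler}
L_{p,S\cup\{v\}}(\psi)=(1-\psi(\varpi_v)^{-1})L_{p,S}(\psi).
\end{equation}

\subsubsection{} We now apply Lemma \ref{Sunits} with $j=n+1$. The values of $c_{v_0}$ vanish near $0$, and so their products with arbitrary functions at the other places belong to $\cS^\circ\otimes\ZZ[G]$. We may therefore replace $c_{v_i}$ by $c'_{v_i}$ for each $i\ge1$ without changing $\beta_{n+1}$. This shows that $\beta_{n+1}$ is the image of the class
\[\beta':=(c_{v_0}\cup c'_{v_1}\cup\dots\cup c'_{v_n})\otimes\nu^{(n+1)}\in H^{n+1}(U_S,\cS^\circ\otimes J).\]
It follows that $\theta_{L,S}$ is the image in $R[G]$ of the element
\[\theta':=\pm\sum_{b\in\Cl_S}\bigl\langle\cL\kappa\cup(b\cdot\beta'),[U_S]\bigr\rangle\in R\otimes J.\]
This proves claim (ii).

\subsubsection{} To prove claim (iii) we compute the image of $\theta'$ in $R\otimes\bar J$, where $\bar J:=J/IJ$. The group $G$ acts trivially on $\bar J$. In the reduction of $\beta'$ we may thus omit the factor $\rec(b)$ from (\ref{twist}) and replace $c_{v_0}$ by the coboundary $u\mapsto1_{u\co_{v_0}}-1_{\co_{v_0}}$ of $1_{\co_{v_0}}$.

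The reduction of $b\cdot\beta'$ is therefore represented by the coboundary of the cochain
\[b\cdot\bigl(1_{\co_{v_0}}\otimes(c'_{v_1}\cup\dots\cup c'_{v_n})\otimes\nu^{(n+1)}\bigr),\]
which has values in $\cS\otimes\bar J$. By (\ref{atzero}), evaluation at $0$ sends this cochain to the cocycle $(-1)^n\rho$, where $\rho:=\rho_1\cup\dots\cup\rho_n$. Let $\partial'$ be the connecting map of the sequence obtained by tensoring (\ref{Sseq}) with $\bar J$. We have shown that, for every $b$, the reduction of $b\cdot\beta'$ is $(-1)^n\partial'\rho$.

The Leibniz rule, applied to cochains that lift $\cL\kappa$ and $\rho$, combines with (\ref{boundary}) to give
\[\cL\kappa\cup\partial'\rho=\pm\partial(\cL\kappa)\cup\rho=\pm\cL e\cup\rho.\]
The image of $\theta'$ in $R\otimes\bar J$ is thus equal to
\begin{equation}\label{almost}
\pm|\Cl_S|\cdot\bigl\langle\cL e\cup\rho_1\cup\dots\cup\rho_n,[U_S]\bigr\rangle.
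\end{equation}
Since $U_S$ is free abelian of finite rank, its cohomology with trivial coefficients consists of alternating forms, and the cup product is the exterior product.

In the logarithmic case $U_S$ has basis $u_1,\dots,u_{r+n}$ and $|\Cl_S|=h_S$. Proposition \ref{logGysin} shows that the $R$-valued form $\cL e$ is $\pm{\rm Reg}$, and so (\ref{almost}) is the required expression.

In the tame case extend $u_1,\dots,u_{r+n}$ to a basis of $U_S$ by elements $\pi_1,\dots,\pi_r$. The homomorphisms $\ord_\p$ vanish on each $u_j$. Proposition \ref{tameGysin} therefore shows that (\ref{almost}) is equal to
\[\pm|\Cl_S|\cdot\det(\ord_\p(\pi_j))_{\p,j}\cdot({\rm Reg}\wedge\rho_1\wedge\dots\wedge\rho_n)(u_1\wedge\dots\wedge u_{r+n}).\]
The absolute value of the determinant is the order of the subgroup generated by $P$ in the ray class group of $\co_{K,S}$ modulo $\fc$. This order is $h_S/|\Cl_S|$, and the proof of Theorem \ref{main} is complete. \qed

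\subsubsection{} It remains to deduce Corollary \ref{residue}. A place $v$ with $\lambda(\varpi_v)\ne0$ exists because $\lambda\ne0$ and, by weak approximation, $\II$ has dense image in the idele class group. The function $L_{p,\{v\}}(\exp(s\lambda))$ is a finite sum of terms $\exp(s\lambda(b))\cL_{\chi_{-s}}(\eta)$, with $b\in\II$ and $\eta\in D^{-2}\Omega$ independent of $s$. It is thus analytic near $0$ by Lemma \ref{Lprops}(ii). The independence of $v$ follows by applying (\ref{Euler}) in two ways to a set of two places.

Let $u_1,\dots,u_{r-1}$ be a basis of $U_\emptyset$. Extend it to a basis of $U_{\{v\}}$ by an element $\pi$ with $f:=\ord_v(\pi)>0$. Since $\lambda$ vanishes on $K^\times$, one has $\sum_\sigma k_\sigma\log_p\sigma(\pi)=-f\lambda(\varpi_v)$. Write $\iota$ for the index of the image of $U_\emptyset$ in $\co_K^\times$ modulo torsion. Theorem \ref{main}(iii) with $L=K$ and $S=\{v\}$ then gives
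\[L_{p,\{v\}}(1)=\theta_{K,\{v\}}=\pm\E\cdot h_{\{v\}}\cdot\iota R_\lambda\cdot f\lambda(\varpi_v).\]
Here $fh_{\{v\}}=|\Cl_\emptyset|$ is the ray class number of $K$ modulo $\fc$, and so $\iota fh_{\{v\}}=(\Nm\fc-1)h_K/w_K$. Dividing by $\lambda(\varpi_v)$ gives the stated residue. \qed

\end{document}
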